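\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Law}{Law}

\begin{document}

\title[Ergodicity of Gibbs dynamics for gKdV]{The infinite-volume limit and ergodicity of Gibbs dynamics for the defocusing gKdV}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing generalized KdV equation on the real line in thermal equilibrium, for nonlinearities of arbitrarily high power. We prove that the Gibbs-distributed solutions with a spatially cut off nonlinearity converge in law, along the full sequence, as the cutoff is removed. We then prove that the limiting stationary solution is weakly mixing in time, hence ergodic, for all but countably many values of the mass parameter (for power nonlinearities, of the temperature). Time correlations decay polynomially in mean square over this parameter. The proofs use neither complete integrability nor a small parameter. They rest on the one-sided propagation of Airy waves, applied forward in time on one side of a window and backward in time on the other.
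\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the defocusing generalized Korteweg--de Vries (gKdV) equation on the real line,
\begin{equation}\label{gkdv}
\partial_t u+\partial_x^3u=\partial_x\big(mu+W'(u)\big),\qquad x,t\in\R,
\end{equation}
where $u$ is real-valued and $m>0$. We assume throughout that, for some $q\geq0$,
\begin{equation}\label{W}
W\in C^2(\R)\text{ is even and convex},\quad W(0)=0,\quad W''(y)\le C(1+|y|)^q .
\end{equation}
The main example is $W(u)=\frac1{p+1}|u|^{p+1}$ with $p>1$. For $p=3$ this is the completely integrable modified KdV equation (mKdV). For $p=4$ it is the defocusing variant of the quartic gKdV, and for odd $p\geq5$ it is the usual defocusing gKdV.

Equation \eqref{gkdv} has the Hamiltonian form $\partial_tu=\partial_x\frac{\delta H_m}{\delta u}$, with
\[
H_m(u)=\int \tfrac12u_x^2+\tfrac m2u^2+W(u)\,dx .
\]
Thermal equilibrium is described by the Gibbs measure ``$d\mu_m=e^{-H_m(u)}du$''. Two questions arise. Is there a canonical dynamics which preserves $\mu_m$? Is this dynamics ergodic, so that time averages agree with Gibbs averages?

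On the torus the first question is settled. Bourgain \cite{B94} proved invariance of the Gibbs measure for KdV and mKdV, Richards \cite{R} for the gauged quartic gKdV, and Chapouto--Kishimoto \cite{CK} for all integer powers; see also \cite{ORT}. The second question has a negative answer there, since $\int u^2dx$ is a non-constant invariant function. The natural setting for ergodicity is therefore the line, where this obstruction disappears.

On the line, Gibbs samples neither decay nor stay bounded, and waves travel arbitrarily fast. Killip--Murphy--Vi\c{s}an \cite{KMV} constructed the KdV flow with white noise data, and Forlano--Killip--Vi\c{s}an \cite{FKV} constructed the mKdV flow with Gibbs data. Both works use complete integrability. For the nonlinear Schr\"odinger equation, Bourgain \cite{B00} treated the cubic case and Bringmann--Staffilani \cite{BS} reached the quintic case. The restriction on the power comes from a Gronwall estimate for differences of solutions. Compactness methods \cite{CdS} apply more widely, but give limits only along subsequences. As for ergodicity, the results for nonlinear equations that we know of concern integrable models: McKean \cite{M} treated the sinh-Gordon equation, and the recent preprint \cite{Mix} proves mixing of the white noise KdV flow, as conjectured in \cite{KMV}.

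To state our results we need some definitions. For $n\geq1$, an \emph{$n$-cutoff} is a continuous function $\chi:\R\to[0,1]$ which equals $1$ on $[-n,n]$ and vanishes for $|x|\geq4n$. We approximate \eqref{gkdv} by the Hamiltonian equation
\begin{equation}\label{cut}
\partial_t u+\partial_x^3u=\partial_x\big(mu+\chi(x)W'(u)\big),
\end{equation}
whose solutions are understood to be continuous and to satisfy the Duhamel formula. Its Gibbs measure is
\begin{equation}\label{gibbs}
d\mu_{m,\chi}=Z^{-1}e^{-\int\chi W(u)dx}\,d\gamma_m ,
\end{equation}
where $\gamma_m$ is the centered Gaussian measure on $C(\R)$ with covariance $(m-\partial_x^2)^{-1}$. We give $C(\R^2)$ the topology of locally uniform convergence, and put $\tau_{t,y}u=u(\cdot+t,\cdot+y)$. For compact $D\subset\R^2$, let $\Lip(D)$ be the set of $\Psi:C(\R^2)\to[-1,1]$ such that $|\Psi(u)-\Psi(v)|\le\sup_D|u-v|$.

Our first theorem constructs the equilibrium dynamics, with no restriction on the power.

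\begin{theorem}[Infinite-volume limit]\label{T1}
Let $m>0$. For every cutoff $\chi$, equation \eqref{cut} has a unique global solution for $\mu_{m,\chi}$-almost every datum, and $\mu_{m,\chi}$ is invariant. Let $\PP_{m,\chi}$ be the law of this solution. There is a probability measure $\PP_m$ on $C(\R^2)$ with the following properties.
\begin{enumerate}[(i)]
\item For every choice of $n$-cutoffs $\chi_n$, we have $\PP_{m,\chi_n}\to\PP_m$ weakly as $n\to\infty$. More precisely, let $0<\eps<1$ and $A>0$. If $\chi$ is an $n$-cutoff, $T\le n^{1-\eps}$ and $\Psi\in\Lip([-T,T]\times[-\frac n2,\frac n2])$, then
\begin{equation}\label{rate}
|\E_{m,\chi}\Psi-\E_m\Psi|\le C_{\eps,A}\,n^{-A},
\end{equation}
with a constant which is locally uniform in $m$.
\item $\PP_m$ is invariant under all translations $\tau_{t,y}$.
\item $\PP_m$-almost every $u$ solves \eqref{gkdv} in the sense of distributions. For every $t$, the law of $u(t)$ is the infinite-volume Gibbs measure $\mu_m=\lim_{n\to\infty}\mu_{m,\chi_n}$.
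\end{enumerate}
\end{theorem}

The next theorem is our main result.

\begin{theorem}[Weak mixing]\label{T2}
For all $m>0$ outside an at most countable set, the time evolution $\tau_{t,0}$ is weakly mixing under $\PP_m$. That is, for all $F,G\in L^2(\PP_m)$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\big|\Cov_m(F,G\circ\tau_{t,0})\big|^2dt=0 .
\]
In particular it is ergodic, and for every $f\in L^1(\mu_m)$,
\[
\lim_{T\to\infty}\frac1T\int_0^Tf(u(t))\,dt=\int f\,d\mu_m\qquad\PP_m\text{-almost surely}.
\]
\end{theorem}

For local observables there is a rate, which involves no averaging in time.

\begin{theorem}[Decay of correlations]\label{T3}
Let $f,g$ be bounded Lipschitz functions on $C([-r,r])$, let $I\subset(0,\infty)$ be a compact interval, and let $\eps>0$. Then, for all $t\geq1$,
\[
\int_I\big|\Cov_m\big(f(u(0)),g(u(t))\big)\big|^2\,dm\le C\,t^{-\frac13+\eps}.
\]
\end{theorem}

By scaling, we can fix the equation and vary the temperature instead.

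\begin{corollary}[Ergodicity at all but countably many temperatures]\label{C1}
Let $p>1$, and let $H$ be the Hamiltonian of
\[
\partial_tu+\partial_x^3u=\partial_x\big(u+|u|^{p-1}u\big).
\]
For every $\beta>0$, the cutoff dynamics with Gibbs measure ``$e^{-\beta H}du$'' converges in law as the cutoff is removed. For all but countably many $\beta$, the limit is weakly mixing.
\end{corollary}

\begin{remark}
We do not prove that $u(t)$ is a function of $u(0)$ under $\PP_m$, and we do not compare $\PP_m$ with limits of periodic solutions. Theorem \ref{T2} is a statement about the shift on trajectories. Whenever $\PP_m$ is carried by a flow, it says that this flow is weakly mixing. In any case, by \eqref{rate}, Theorem \ref{T3} also holds for the deterministic Hamiltonian flows \eqref{cut}, uniformly in $n\geq t^{1+\eps}$.
\end{remark}

\begin{remark}
In Theorem \ref{T2} the dynamics and the measure come from the same Hamiltonian $H_m$. Removing the term $m\partial_xu$ by a change of frame gives a stationary solution of the pure power equation which also preserves $\mu_m$. We make no claim about ergodicity in that frame. We also do not know whether the exceptional set in Theorem \ref{T2} is empty.
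\end{remark}

We now describe the two ideas behind the proofs.

\subsection{Locality in equilibrium}

Airy waves move to the left. As Kato \cite{K} observed, the Airy flow is therefore smoothing, forward in time, in spaces with the weight $e^{\kappa x}$. It follows that a modification of the equation or of the data far to the \emph{left} of a window has an exponentially small effect on the window. There is no such bound for modifications far to the \emph{right}. These reach the window through high frequencies, and may be amplified by large values of the solution.

In equilibrium we can avoid estimating this effect. Since the Gibbs measure is invariant, we may sample the solution at the \emph{final} time and solve backward. Waves then move to the right, and it is modifications on the right which are harmless. We change the cutoff on one side at a time, using a different direction of time for each side. The two steps use different couplings, so the conclusion concerns only the law of the solution. The gain is exponential in the distance, which is why the power of the nonlinearity plays no role.

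\subsection{The Galilean transformation and ergodicity}

Define
\begin{equation}\label{boost}
(\G_\delta u)(t,x)=u(t,x-\delta t).
\end{equation}
If $u$ solves \eqref{gkdv} with parameter $m+\delta$, then $\G_\delta u$ solves \eqref{gkdv} with parameter $m$. For a fixed state which is mixing in space, time averages behave ergodically in all but a few frames. This principle goes back to Pugh--Shub \cite{PS}, and was developed for infinite lattice systems by Ampelogiannis--Doyon \cite{AD}. It gives no information about a prescribed frame, and in Theorem \ref{T2} the state changes together with the frame.

We show that, up to time $T$, the law of $\G_\delta u$ under $\PP_{m+\delta}$ differs from $\PP_m$ by about $|\delta|T^{1/2}$ (Proposition \ref{P:lip}). During this time the two frames separate by the much larger distance $|\delta|T$. A structure which stays at rest under $\PP_{m+\delta}$ is thus visible under $\PP_m$, as a structure moving with speed $|\delta|$. A single state has room for only boundedly many such structures of a given strength, and this leads to countability. The comparison of nearby equilibrium states is in the spirit of the entropy proof of the Mermin--Wagner theorem \cite{FP} and of the density perturbation method for exclusion processes \cite{BSe}. The difficulty here is that infinitely many modes enter the window in finite time.

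\smallskip

The paper is organized as follows. Section \ref{S:lin} collects linear estimates. Section \ref{S:nl} states four propositions about a truncated equation. We use them to prove Theorem \ref{T1} in Section \ref{S:limit}, and Theorems \ref{T2} and \ref{T3} and Corollary \ref{C1} in Section \ref{S:erg}. The four propositions are proved in Section \ref{S:proofs}.

\section{Linear estimates}\label{S:lin}

Fix a compact interval $I\subset(0,\infty)$. All mass parameters lie in $I$, and $\kappa=\min_I\sqrt m$. Unless indicated otherwise, constants depend only on $I$, $W$ and the exponents in play. For $a\in\R$ we set
\[
\|w\|_a=\sup_{x\in\R}e^{\kappa(x-a)}|w(x)| .
\]

Let $S_m(t)$ be the Fourier multiplier $e^{it\omega(\xi)}$, where $\omega(\xi)=\xi^3+m\xi$. It acts on tempered distributions. Its kernel is
\[
G_t(x)=(3t)^{-1/3}\Ai\big((x+mt)(3t)^{-1/3}\big),\qquad G_{-t}(x)=G_t(-x)\qquad(t>0).
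\]

\begin{lemma}\label{L:airy}
For $t>0$ and $j=0,1$,
\[
\int|\partial_x^jG_t(x)|e^{\kappa x}dx\le Ct^{-\frac14-\frac j2}e^{Ct}.
\]
For $0<|t|\le T$, we have $|\partial_xG_t(x)|\le C_T|t|^{-3/4}(1+|x|)^{1/4}$.
\end{lemma}

\begin{proof}
Recall that $|\Ai(y)|\lesssim|y|^{-1/4}$ and $|\Ai'(y)|\lesssim(1+|y|)^{1/4}$, and that both are $O(e^{-y^{3/2}/2})$ for $y\geq0$. This gives the pointwise bound. With $s=(3t)^{1/3}$, the integral is at most $s^{-j}\int|\Ai^{(j)}(y)|e^{\kappa sy}dy$. In the last integral, $y>0$ contributes $O(e^{Cs^3})$. The region $y<0$ contributes $O(s^{-3/4})$ if $j=0$, and $O(s^{-1}+s^{-5/4})$ if $j=1$.
\end{proof}

\begin{lemma}\label{L:gron}
Let $\Lambda\geq1$, and let $\varphi\geq0$ be such that $t^{1/4}\varphi(t)$ is bounded on $(0,T]$. If
\[
\varphi(t)\le bt^{-1/4}e^{C_1t}+C_1\Lambda\int_0^t(t-s)^{-3/4}e^{C_1(t-s)}\varphi(s)\,ds ,
\]
then $\varphi(t)\le2bt^{-1/4}e^{C\Lambda^4t}$, where $C$ depends only on $C_1$.
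\end{lemma}

\begin{proof}
Let $\Theta=\sup t^{1/4}e^{-(C_1+\lambda)t}\varphi(t)$. Splitting at $s=t/2$, we find
\[
t^{1/4}\int_0^t(t-s)^{-3/4}s^{-1/4}e^{-\lambda(t-s)}ds\le C\lambda^{-1/4}.
\]
Hence $\Theta\le b+C\Lambda\lambda^{-1/4}\Theta$. Take $\lambda$ to be a large multiple of $\Lambda^4$.
\end{proof}

Let $X$ be the set of $u_0\in C(\R)$ of at most linear growth for which $z(t)=S_m(t)u_0$ is continuous on $\R^2$ and grows at most linearly in $x$, locally uniformly in $t$. This set does not depend on $m$. If $u_0$ has law $\gamma_{m'}$, then $z$ is a stationary Gaussian field on $\R^2$, and
\begin{equation}\label{gauss}
\E|z(t,x)-z(0,0)|^2\le C(|x|+|t|^{1/3})\qquad(|t|,|x|\le1).
\end{equation}
Kolmogorov's criterion and the Borel--Cantelli lemma give $\gamma_{m'}(X)=1$.

Finally, we recall two inequalities of Brascamp and Lieb.

\begin{lemma}[{\cite[Theorems 4.1 and 5.1]{BL}}]\label{L:BL}
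On a finite-dimensional Euclidean space, let $\nu$ be the probability measure with density proportional to $e^{-\frac12\langle Qy,y\rangle-U(y)}$, where $Q$ is positive definite and $U$ is even and convex.
\begin{enumerate}[(a)]
\item $\Var_\nu F\le\int\langle Q^{-1}\nabla F,\nabla F\rangle\,d\nu$ for $F\in C^1\cap L^2(\nu)$.
\item For linear $\ell$ and $k\geq1$, the moment $\int|\ell|^kd\nu$ is at most its value for $U=0$.
\end{enumerate}
\end{lemma}

\section{Nonlinear estimates}\label{S:nl}

We first truncate the nonlinearity in amplitude. Fix a smooth even function $\theta:\R\to[0,1]$ which equals $1$ on $[-2,2]$ and is supported in $[-3,3]$. For $K\geq1$, define $W_K$ by $W_K''(y)=\theta(y/K)W''(y)$ and $W_K(0)=W_K'(0)=0$. Then $W_K$ is even and convex, $W_K=W$ on $[-K,K]$, $0\le W_K\le W$, $|W_K'|\le|W'|$, and
\[
|W_K'|+W_K''\le\Lambda:=CK^{q+1},\qquad\Lambda\geq1.
\]
Let $\nu_{m,\chi,K}$ be the measure \eqref{gibbs} with $W$ replaced by $W_K$.

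A \emph{moving $n$-cutoff} on $[0,T]$ is a function $\chi(t,x)$ such that $\chi$ and $\partial_t\chi$ are continuous and each $\chi(t,\cdot)$ is an $n$-cutoff. We consider the truncated equation
\begin{equation}\label{duh}
u(t)=z(t)+\int_0^t\partial_xG_{t-s}*\big(\chi(s)W_K'(u(s))\big)\,ds,\qquad z(t)=S_m(t)u_0 .
\end{equation}
By Lemma \ref{L:airy}, this is a weakly singular Volterra equation on the box
\[
B=[0,T]\times[-4n,4n],
\]
with a Lipschitz nonlinearity. For every $z\in C(B)$, Picard iteration gives a unique solution in $C(B)$, which depends continuously on $z$. If $u_0\in X$, then \eqref{duh} defines $u$ for all $x$, and Lemma \ref{L:airy} shows that $u(t)\in X$. The same holds backward in time, so the solution maps are measurable bijections of $X$. We will use the symmetry
\begin{equation}\label{refl}
u(t,x)\mapsto u(T-t,-x),\qquad\chi(t,x)\mapsto\chi(T-t,-x),
\end{equation}
which takes solutions to solutions.

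The first proposition expresses the one-sided propagation.

\begin{proposition}[Deterministic estimates]\label{P:det}
Let $u^1,u^2$ solve \eqref{duh} on $[0,T]$ with the same $m$ and $K$, and with moving cutoffs $\chi^1,\chi^2$. Let $1\le t\le T$.
\begin{enumerate}[(a)]
\item If $u^1(0),u^2(0)\in X$ and $\chi^1=\chi^2$ for $x\geq a$, then
\[
\|u^1(t)-u^2(t)\|_a\le Ce^{C\Lambda^4t}\big(1+\|u^1(0)-u^2(0)\|_a\big).
\]
\item If $\chi^1=\chi^2$ is a moving $n$-cutoff and the free parts are $z^1,z^2\in C(B)$, then
\[
\sup_{|x|\le4n}|u^1(t,x)-u^2(t,x)|\le Ce^{8\kappa n+C\Lambda^4T}\sup_B|z^1-z^2| .
\]
\end{enumerate}
\end{proposition}

The remaining three propositions are probabilistic. Their constants do not depend on $n$, $K$, $T$ or the cutoffs.

\begin{proposition}[Static estimates]\label{P:stat}\leavevmode
\begin{enumerate}[(a)]
\item Let $\phi$ have law $\nu_{m,\chi,K}$ or $\mu_{m,\chi}$. For all $k\geq1$ and $x,x'\in\R$,
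\[
\E\sup_{|y-x|\le1}|\phi(y)|^k\le C_k,\qquad\E|\phi(x)-\phi(x')|^k\le C_k|x-x'|^{k/2}.
\]
\item Let $\chi^1=\chi^2$ on $[a,\infty)$. There are $\phi^i$ with law $\nu_{m,\chi^i,K}$, $i=1,2$, such that $\phi^2$ is independent of $\phi^1|_{(-\infty,a]}$ and $\E\|\phi^1-\phi^2\|_a\le C$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Almost invariance]\label{P:inv}
Let $u$ solve \eqref{duh} with a moving cutoff $\chi$, and let $u(0)$ have law $\nu_{m,\chi(0),K}$. Then
\[
\big\|\Law u(T)-\nu_{m,\chi(T),K}\big\|_{TV}\le C\int_0^T\|\partial_t\chi(t)\|_{L^2(\R)}\,dt .
\]
In particular, $\nu_{m,\chi,K}$ is invariant if $\chi$ does not depend on time.
\end{proposition}

In the last proposition we change the mass in the measure, but not in the equation. The two measures are mutually singular. Nevertheless, the effect is of the same size as if the mass were changed only on an interval of length $n$.

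\begin{proposition}[Change of mass]\label{P:mass}
Let $\chi$ be a time-independent $n$-cutoff, $T\geq1$ and $\Lambda^4T\le n$. Let $u$ and $u'$ both solve \eqref{duh} with parameter $m$, with data of law $\nu_{m,\chi,K}$ and $\nu_{m',\chi,K}$ respectively. Then, for $\Psi\in\Lip([1,T]\times[-n,n])$,
\[
|\E\Psi(u)-\E\Psi(u')|\le C\big(|m-m'|\sqrt n+e^{-n}\big).
\]
\end{proposition}

These propositions are proved in Section \ref{S:proofs}.

\section{The infinite-volume limit}\label{S:limit}

In this section we prove Theorem \ref{T1}.

\subsection{Removing the amplitude truncation}

Let $\chi$ be a time-independent $n$-cutoff, and let $\PP^K_{m,\chi}$ be the law of the solution of \eqref{duh} with data of law $\nu_{m,\chi,K}$. By Proposition \ref{P:inv}, this solution is stationary in time.

\begin{lemma}\label{L:hold}
Under $\PP^K_{m,\chi}$, for all $k\geq1$ and $|t-t'|,|x-x'|\le1$,
\begin{equation}\label{hold}
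\|u(t,x)\|_{L^k}\le C_k,\qquad\|u(t,x)-u(t',x')\|_{L^k}\le C_k\big(|t-t'|^{\frac17}+|x-x'|^{\frac12}\big).
\end{equation}
\end{lemma}

\begin{proof}
For $t=t'$ this is Proposition \ref{P:stat}(a). Let $\rho_h$ be a compactly supported mollifier at scale $h\le1$. Then $\|u(t,x)-\rho_h*u(t,x)\|_{L^k}\le C_kh^{1/2}$. The equation gives
\[
\partial_t(\rho_h*u)=-\rho_h'''*u+\rho_h'*\big(mu+\chi W_K'(u)\big),
\]
and by \eqref{W} the right side is $O(h^{-3})$ in $L^k$. Take $h=|t-t'|^{2/7}$.
\end{proof}

By Kolmogorov's criterion and a union bound over unit squares, for $T\geq1$,
\[
\PP^K_{m,\chi}\Big(\sup_{|t|\le T,\,|x|\le4n}|u(t,x)|>K\Big)\le C_k\,nTK^{-k}.
\]
Outside this event, $u$ solves \eqref{cut} for $|t|\le T$. The measures $\nu_{m,\chi,K}$ and $\mu_{m,\chi}$ have the same conditional law given $\{\sup_{|x|\le4n}|u_0|\le K\}$. By Proposition \ref{P:stat}(a), they therefore differ by at most $C_knK^{-k}$ in total variation. Letting $K\to\infty$, we see that \eqref{cut} has a global solution $\mu_{m,\chi}$-almost surely. It is unique, since on a compact time interval any solution also solves \eqref{duh} for large $K$. Moreover, for the restrictions to $|t|\le T$,
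\begin{equation}\label{trunc}
\|\PP_{m,\chi}-\PP^K_{m,\chi}\|_{TV}\le C_k\,nTK^{-k}.
\end{equation}
Hence $\PP_{m,\chi}$ is stationary in time and satisfies \eqref{hold}.

\subsection{Independence of the cutoff}

\begin{proposition}[Locality]\label{P:loc}
There is $c_0\in(0,1]$ with the following property. Let $T\geq2$ and $\Lambda^4T\le c_0n$. For $i=1,2$, let $\chi^i$ be a moving $n$-cutoff on $[0,T]$, and let $u^i$ be the corresponding solution of \eqref{duh} with data of law $\nu_{m,\chi^i(0),K}$. Then, for $\Psi\in\Lip([1,T-1]\times[-\frac n2,\frac n2])$,
\[
|\E\Psi(u^1)-\E\Psi(u^2)|\le Ce^{-\kappa n/4}+C\sum_{i=1}^2\int_0^T\|\partial_t\chi^i\|_{L^2}\,dt .
\]
\end{proposition}

\begin{proof}
Let $\chi^3=\chi^1$ for $x\geq0$ and $\chi^3=\chi^2$ for $x\le0$, and define $u^3$ accordingly. Then $\chi^3$ is a moving $n$-cutoff. It agrees with $\chi^1$ for $x\geq-n$, and with $\chi^2$ for $x\le n$.

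We compare $u^1$ and $u^3$ forward in time. Couple their data by Proposition \ref{P:stat}(b) with $a=-n$. By Proposition \ref{P:det}(a), for small $c_0$,
\[
\E\sup_{1\le t\le T,\ x\geq-n/2}|u^1-u^3|\le Ce^{-\kappa n/2}e^{C\Lambda^4T}\le Ce^{-\kappa n/4}.
\]
Thus $|\E\Psi(u^1)-\E\Psi(u^3)|\le Ce^{-\kappa n/4}$.

We compare $u^2$ and $u^3$ backward in time. For $i=2,3$, let $\hat u^i$ be the solution with cutoff $\chi^i$ whose value at time $T$ has law $\nu_{m,\chi^i(T),K}$. A solution is determined by its value at time $T$, so Proposition \ref{P:inv} gives
\[
|\E\Psi(u^i)-\E\Psi(\hat u^i)|\le C\int_0^T\|\partial_t\chi^i\|_{L^2}\,dt .
\]
After the reflection \eqref{refl}, the cutoffs $\chi^2,\chi^3$ agree for $x\geq-n$, and $\hat u^2,\hat u^3$ have Gibbs initial data. The previous paragraph then gives $|\E\Psi(\hat u^2)-\E\Psi(\hat u^3)|\le Ce^{-\kappa n/4}$. Adding these bounds completes the proof.
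\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Given $\eps\in(0,1)$, choose
\begin{equation}\label{K}
K=n^{\eps/(8q+8)},\qquad\text{so that}\quad\Lambda^4\le Cn^{\eps/2}.
\end{equation}
For $T\le Cn^{1-\eps}$ and large $n$, we then have $\Lambda^4T\le c_0n$, and the right side of \eqref{trunc} is $O(n^{-A})$ for every $A$. Let $\Psi$ be as in (i). Shift time by $T+1$, and apply Proposition \ref{P:loc} on an interval of length $2T+2$. Together with \eqref{trunc}, this gives
\begin{equation}\label{two}
|\E_{m,\chi^1}\Psi-\E_{m,\chi^2}\Psi|\le Cn^{-A}
\end{equation}
for any two $n$-cutoffs $\chi^1,\chi^2$.

The function $\theta_n=\theta(\cdot/n)$ is an $n'$-cutoff for all $n'\in[n,2n]$. Summing over dyadic scales, we see that \eqref{two} remains true when $\chi^2$ is an $n'$-cutoff for any $n'\geq n$. The laws $\PP_{m,\chi}$ are tight by \eqref{hold}. Hence they converge to a limit $\PP_m$ which does not depend on the cutoffs, and \eqref{rate} holds. The limit also satisfies \eqref{hold}.

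Stationarity in time passes to the limit. The translate $\theta_n(\cdot-y)$ is an $n$-cutoff for large $n$, so $\PP_m$ is also invariant under spatial translations. On a bounded open set, $\PP_{m,\theta_n}$ is eventually carried by the distributional solutions of \eqref{gkdv}, and these form a closed subset of $C(\R^2)$. This proves (ii) and (iii).
\end{proof}

\section{Decay of correlations and weak mixing}\label{S:erg}

\subsection{Dependence on the mass parameter}

\begin{proposition}\label{P:lip}
Let $\eps>0$, $T\geq1$ and $m,m+\delta\in I$. For all $\Psi\in\Lip([-T,T]^2)$,
\[
\big|\E_{m+\delta}(\Psi\circ\G_\delta)-\E_m\Psi\big|\le C\big(|\delta|T^{\frac12+\eps}+T^{-1}\big).
\]
\end{proposition}

\begin{proof}
We may assume that $T$ is large and $|\delta|\le1$. Put $m'=m+\delta$, $T'=2T+2$ and $n=T^{1+\eps}$. Choose $K$ as in \eqref{K}, with $\eps/(1+\eps)$ in place of $\eps$. We have
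\begin{equation}\label{comm}
\tau_{t,\delta t}\,\G_\delta=\G_\delta\,\tau_{t,0}.
\end{equation}
By Theorem \ref{T1}(ii), we may therefore replace $\Psi$ by $\Psi\circ\tau_{T+1,\delta(T+1)}$. Then both $\Psi$ and $\Psi\circ\G_\delta$ belong to $\Lip([1,T'-1]\times[-\frac n2,\frac n2])$.

The function $\chi(t,x)=\theta_n(x+\delta t)$ is a moving $n$-cutoff on $[0,T']$, and $\|\partial_t\chi\|_{L^2}\le C|\delta|n^{-1/2}$. Let $v$ solve \eqref{duh} with parameter $m'$, cutoff $\chi$, and data of law $\nu_{m',\theta_n,K}$. We compare $\chi$ with the time-independent cutoff $\theta_n$. By Proposition \ref{P:loc}, \eqref{trunc} and \eqref{rate},
\[
|\E_{m'}(\Psi\circ\G_\delta)-\E\Psi(\G_\delta v)|\le C\big(|\delta|Tn^{-1/2}+n^{-1}\big).
\]
Now $\G_\delta v$ solves \eqref{duh} with parameter $m$ and cutoff $\theta_n$, and its data have law $\nu_{m',\theta_n,K}$. By Proposition \ref{P:mass}, \eqref{trunc} and \eqref{rate},
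\[
|\E\Psi(\G_\delta v)-\E_m\Psi|\le C\big(|\delta|\sqrt n+n^{-1}\big).
\]
Since $Tn^{-1/2}\le\sqrt n\le T^{1/2+\eps}$, the result follows.
\end{proof}

Fix $f,g\in\Lip([-r,r]^2)$. In the rest of this section constants may depend on $r$. Set
\[
c_m(t,y)=\Cov_m(f,g\circ\tau_{t,y}).
\]
Apply Proposition \ref{P:lip} to $\frac12f\cdot(g\circ\tau_{t,\delta t})$, to $f$ and to $g$, and use \eqref{comm}. For $|\delta|\le1$, $T\geq1$ and $|t|\le T$, we obtain
\begin{equation}\label{transfer}
|c_{m+\delta}(t,0)-c_m(t,\delta t)|\le C\big(|\delta|T^{\frac12+\eps}+T^{-1}+\varpi(\delta)\big),
\end{equation}
where
\[
\varpi(\delta)=\sup_{m\in I}\E_m\big(|f-f\circ\G_\delta|+|g-g\circ\G_\delta|\big).
\]
By \eqref{hold} and Kolmogorov's criterion, $\varpi(\delta)\to0$ as $\delta\to0$. In particular, $c_m(t,0)$ is continuous in $m$. If $f$ and $g$ depend only on $u(0)$, then $\varpi=0$.

\subsection{Decay of correlations}

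\begin{proof}[Proof of Theorem \ref{T3}]
We may assume that $f,g\in\Lip(\{0\}\times[-r,r])$. Apply Proposition \ref{P:stat}(b) with $\chi^1=\chi^2$ and $a=r$, and then let $K\to\infty$ and $n\to\infty$. This gives
\[
|\Cov_m(g,g\circ\tau_{0,y})|\le Ce^{-\kappa|y|}.
\]
By Young's inequality, the random variable $\int\psi(y)\,g\circ\tau_{t,y}\,dy$ has variance at most $C\|\psi\|_{L^2}^2$, for every $t$ and every $\psi\in C_c(\R)$. By duality,
\begin{equation}\label{bessel}
\int_\R|c_m(t,y)|^2dy\le C\qquad\text{for all }t.
\end{equation}
Let $J\subset I$ be an interval of length at most $\ell=t^{-2/3}$, and fix $m\in J$. By \eqref{transfer} with $T=t$, and \eqref{bessel},
\[
\int_J|c_{m'}(t,0)|^2dm'\le2\int_\R|c_m(t,\delta t)|^2d\delta+C\ell^3t^{1+2\eps}\le\frac Ct+C\ell^3t^{1+2\eps}.
\]
We cover $I$ by $O(1/\ell)$ such intervals and obtain the bound $Ct^{-1/3+2\eps}$.
\end{proof}

\subsection{The space-time spectral measure}

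From now on $g=f\in\Lip([-r,r]^2)$. The function $c_m$ is continuous and positive definite. By Bochner's theorem there is a measure $\sigma_m$ on $\R^2$, of mass at most $1$, such that
\[
c_m(t,y)=\int e^{i(\lambda t+\xi y)}\,d\sigma_m(\lambda,\xi).
\]

\begin{lemma}\label{L:atom}
For every $m$, the measure $\sigma_m$ has no atoms.
\end{lemma}

\begin{proof}
We first show that, for each fixed $t\geq2r+2$,
\begin{equation}\label{far}
c_m(t,y)\to0\qquad\text{as }y\to+\infty .
\end{equation}
Take $n=10y$, and $K$ as in \eqref{K} with $\eps=\frac12$. By \eqref{rate} and \eqref{trunc}, it suffices to estimate the covariance under $\PP^K_{m,\theta_n}$. Put $\phi=u(r+1)$ and $a=y/2$. Write $f(u)=F_1(\phi)$ and $f(\tau_{t,y}u)=F_2(\phi)$. Thus $F_1$ is computed by solving backward in time, and $F_2$ by solving forward.

By Proposition \ref{P:stat}(b), there is a copy $\phi'$ of $\phi$, independent of $\phi|_{(-\infty,a]}$, with $\E\|\phi-\phi'\|_a\le C$. Proposition \ref{P:det}(a) gives
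\[
\E|F_2(\phi)-F_2(\phi')|\le Ce^{-\kappa y/2}e^{C\Lambda^4t}=o(1).
\]
Next let $\phi''$ be a conditionally independent copy of $\phi$ given $\phi|_{(-\infty,a]}$. It agrees with $\phi$ for $x\le a$. Proposition \ref{P:stat}(a) and the reflected form of Proposition \ref{P:det}(a) give $\E|F_1(\phi)-F_1(\phi'')|=o(1)$. Hence $F_1(\phi)$ is within $o(1)$ in $L^1$ of its conditional expectation given $\phi|_{(-\infty,a]}$. That conditional expectation is independent of $F_2(\phi')$, and \eqref{far} follows.

Now fix $(\lambda_0,\xi_0)$. As $L\to\infty$, the average of $e^{-i(\lambda_0t+\xi_0y)}c_m(t,y)$ over a square of side $L$ tends to $\sigma_m(\{(\lambda_0,\xi_0)\})$, uniformly in the position of the square. For fixed $L$, \eqref{far} shows that this average tends to $0$ when the square lies in $\{t\geq2r+2\}$ and moves to $y=+\infty$. So the mass of the point is zero.
\end{proof}

\subsection{Weak mixing}

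\begin{proof}[Proof of Theorem \ref{T2}]
For $f$ as above and $\eta>0$, let
\[
\mathcal E(f,\eta)=\big\{m\in I:\ \sigma_m(\{\lambda\}\times\R)\geq\eta\text{ for some }\lambda\in\R\big\}.
\]
We claim that this set is finite. Suppose not. Then there are $m\in I$ and points $m+\delta_j\in\mathcal E(f,\eta)$ with $0<|\delta_{j+1}|\le\frac12|\delta_j|$. Let $\lambda_j$ be the corresponding frequencies, and put $T_j=|\delta_j|^{-3/2}$. By \eqref{transfer} with $\eps=\frac1{10}$,
\begin{equation}\label{close}
\sup_{|t|\le T_j}|c_{m+\delta_j}(t,0)-c_m(t,\delta_jt)|\to0 .
\end{equation}
Let $\Phi(s)=(\frac2s\sin\frac s2)^2$, which is the Fourier transform of $(1-|t|)_+$. Integrate the difference in \eqref{close} against $T_j^{-1}(1-|t|/T_j)_+e^{-i\lambda_jt}$. Since $\Phi\geq0$ and $\Phi(0)=1$, we find
\[
\int\Phi\big(T_j(\lambda+\delta_j\xi-\lambda_j)\big)\,d\sigma_m=\int\Phi\big(T_j(\lambda-\lambda_j)\big)\,d\sigma_{m+\delta_j}+o(1)\geq\eta-o(1).
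\]
Put $M=4\eta^{-1/2}$, and consider the strips
\[
E_j=\{(\lambda,\xi):|\lambda+\delta_j\xi-\lambda_j|\le M/T_j\}.
\]
Since $\Phi(s)\le\min(1,4s^{-2})$, we have $\sigma_m(E_j)\geq\eta/2$ for large $j$.

If $j'>j$, the slopes of $E_j$ and $E_{j'}$ differ by at least $|\delta_j|/2$. Hence $E_j\cap E_{j'}$ has diameter at most $CM/(T_j|\delta_j|)=CM|\delta_j|^{1/2}$. For a finite measure without atoms, the measure of a set tends to zero uniformly with its diameter. By Lemma \ref{L:atom}, it follows that $\sup_{j'>j}\sigma_m(E_j\cap E_{j'})\to0$ as $j\to\infty$. Fix an integer $N\geq4/\eta$. The union of $N$ consecutive strips $E_j$ then has measure at least $2-o(1)$. This contradicts $\sigma_m(\R^2)\le1$, and proves the claim.

There is a countable family of functions $f$ whose span is dense in $L^2(\PP_m)$ for every $m$. Indeed, we may use suitably normalized Lipschitz functions of finitely many values of $u$ at rational points. Let $\mathcal E$ be the union of the sets $\mathcal E(f,1/k)$ over this family, over $k\in\mathbb N$, and over a sequence of intervals $I$ exhausting $(0,\infty)$. Then $\mathcal E$ is at most countable.

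If $m\notin\mathcal E$, then for each $f$ in the family, the spectral measure of $f-\E_mf$ for the time evolution has no atoms. So the time evolution has purely continuous spectrum on the orthogonal complement of the constants. By Wiener's lemma this is weak mixing. The last assertion is Birkhoff's ergodic theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Put $s=\beta^{-\frac{p-1}{p+3}}$ and $u(t,x)=s^{\frac2{p-1}}\tilde u(s^3t,sx)$. Then $\tilde u$ solves \eqref{gkdv} with $W(y)=\frac1{p+1}|y|^{p+1}$ and $m=s^{-2}=\beta^{\frac{2(p-1)}{p+3}}$, and $\beta H(u)=H_m(\tilde u)$. The scaling takes cutoffs to cutoffs, and $\beta\mapsto m$ is a bijection of $(0,\infty)$. Now apply Theorems \ref{T1} and \ref{T2}.
\end{proof}

\section{Proof of the nonlinear estimates}\label{S:proofs}

\subsection{Deterministic estimates}

\begin{proof}[Proof of Proposition \ref{P:det}]
Let $w=u^1-u^2$. For (a) we may assume that $\|w(0)\|_a<\infty$. Then $S_m(t)w(0)=G_t*w(0)$ for $t>0$. To see this, restrict $w(0)$ to $[-R,R]$, and let $R\to\infty$ using Lemma \ref{L:airy}. Since $\chi^1-\chi^2$ is supported in $x\le a$,
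\[
\|\chi^1W_K'(u^1)-\chi^2W_K'(u^2)\|_a\le\Lambda(\|w\|_a+1).
\]
The function on the left is also bounded and compactly supported. By Lemma \ref{L:airy}, $\varphi(t)=1+\|w(t)\|_a$ therefore satisfies the hypotheses of Lemma \ref{L:gron}, with $b=C(1+\|w(0)\|_a)$. This proves (a).

For (b), apply Lemma \ref{L:gron} in the same way to
\[
\varphi(t)=\sup_{|x|\le4n}e^{\kappa(x-4n)}|w(t,x)|,\qquad b=\sup_B|z^1-z^2| .\qedhere
\]
\end{proof}

\subsection{Finite-dimensional approximation}\label{S:gal}

\begin{proof}[Proof of Proposition \ref{P:inv}]
Let $V_j$ be the space of real trigonometric polynomials with period $L_j>8n$ and frequencies $|\xi|\le j$, with the $L^2$ inner product over one period. On $V_j$ consider
\[
\partial_tu_j=\partial_x\nabla H^t(u_j),\qquad H^t(\phi)=\frac12\int_{-L_j/2}^{L_j/2}(\phi_x^2+m\phi^2)\,dx+\int\chi(t)W_K(\phi)\,dx .
\]
The operator $\partial_x$ is skew-adjoint on $V_j$. So the vector field is divergence-free and orthogonal to $\nabla H^t$. Let $\Phi_t$ be its flow, and let $\rho_t=e^{-H^t}/Z_t$ be the normalized Gibbs density. Then $\frac d{dt}(\rho_t\circ\Phi_t)=(\partial_t\rho_t)\circ\Phi_t$. Since $\Phi_t$ preserves volume,
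\[
\|\rho_T\circ\Phi_T-\rho_0\|_{L^1}\le\int_0^T\|\partial_t\rho_t\|_{L^1}dt\le\int_0^T\big(\Var_{\rho_t}Y_t\big)^{1/2}dt,
\]
where $Y_t=\int\partial_t\chi\,W_K(\phi)\,dx$. By Lemma \ref{L:BL}(b), all moments of $\phi(x)$ under $\rho_t$ are bounded uniformly. By Lemma \ref{L:BL}(a) and \eqref{W},
\[
\Var_{\rho_t}Y_t\le m^{-1}\int|\partial_t\chi|^2\,\E_{\rho_t}|W'(\phi(x))|^2\,dx\le C\|\partial_t\chi\|_{L^2}^2 .
\]
This proves the proposition for the finite-dimensional system.

It remains to pass to the limit. The function $u_j$ satisfies \eqref{duh} with free part $z_j=S_m(t)u_j(0)$, and with $\partial_xG_t(x)$ replaced by
\[
\Gamma_j(t,x)=\frac1{L_j}\sum_{\xi\in\frac{2\pi}{L_j}\mathbb Z,\ |\xi|\le j}i\xi\,e^{i(x\xi+t\omega(\xi))}.
\]
For fixed $j$ and $L_j\to\infty$, this Riemann sum converges locally uniformly to the corresponding integral over $[-j,j]$. For $(t,x)$ in a compact set, we estimate that integral on dyadic blocks $|\xi|\sim2^l$. If $2^l\le C|t|^{-1/2}$, van der Corput's lemma bounds the block by $C2^{l/2}|t|^{-1/2}$. For larger $2^l$, with $C$ large, the phase has derivative at least $|t|\xi^2$, and the block is $O(2^{-l}|t|^{-1})$. Thus the integrals are $O(|t|^{-3/4})$ uniformly in $j$, and they converge for $t\neq0$ as $j\to\infty$. If $L_j$ grows fast enough, we conclude that $\Gamma_j\to\partial_xG$ in $L^1_{\rm loc}(\R^2)$. Since $W_K'$ is bounded, $u_j$ solves \eqref{duh} with the true kernel and with free part $z_j+o(1)$, locally uniformly.

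Under the Gaussian measure on $V_j$, the fields $z_j$ satisfy \eqref{gauss} uniformly, and their covariances converge. So $z_j$ converges in law in $C(\R^2)$. The Gibbs weights are bounded, positive and continuous. Hence $z_j$ also converges in law under $\rho_0$, and the measures $\rho_t$ converge weakly on $C(\R)$ to $\nu_{m,\chi(t),K}$. By continuous dependence on the free part, $u_j(T)\to u(T)$ in law. The total variation distance is lower semicontinuous under weak convergence, and the proposition follows.
\end{proof}

\subsection{Static estimates}

\begin{proof}[Proof of Proposition \ref{P:stat}]
By Lemma \ref{L:BL}(b), the bounds $\E|\phi(x)|^k\le C_k$ and $\E|\phi(x)-\phi(x')|^k\le C_k|x-x'|^{k/2}$ hold for the finite-dimensional measures of Section \ref{S:gal}. They pass to $\nu_{m,\chi,K}$ by Fatou's lemma, and then to $\mu_{m,\chi}$ as $K\to\infty$. Kolmogorov's criterion gives the bound on the supremum. This proves (a).

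For (b), recall that under $\gamma_m$ the field $\phi$ is the stationary solution of $d\phi=-\sqrt m\,\phi\,dx+d\mathsf B$, where $\mathsf B$ is a Brownian motion. For $x\geq a$, put
\[
h(x,y)=\E_{\gamma_m}\Big[\exp\Big(-\int_x^\infty\chi^iW_K(\phi)\,dx'\Big)\,\Big|\,\phi(x)=y\Big].
\]
This does not depend on $i$. By the Doob $h$-transform, under $\nu_{m,\chi^i,K}$ we have, for $x\geq a$,
\begin{equation}\label{sde}
d\phi=\big(-\sqrt m\,\phi+\partial_y\log h(x,\phi)\big)dx+d\mathsf B ,
\end{equation}
with a Brownian motion $\mathsf B$ independent of $\phi|_{(-\infty,a]}$.

Given $\phi(x)=y$, the process $\phi(x')$ is $ye^{-\sqrt m(x'-x)}$ plus a centered Gaussian process whose law does not depend on $y$. Marginals of log-concave functions are log-concave (Pr\'ekopa's theorem; see \cite{BL}). Applying this to Riemann sums, we see that $\log h$ is concave in $y$. Differentiating twice gives $\partial_y^2\log h\geq-\Lambda/(2\sqrt m)$. So the drift in \eqref{sde} is Lipschitz in $y$, with derivative at most $-\sqrt m$. It vanishes at $y=0$ because $h$ is even in $y$.

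Sample $\phi^1$ and $\phi^2$ independently on $(-\infty,a]$. Continue both by \eqref{sde}, using the same independent Brownian motion. Then $\phi^2$ is independent of $\phi^1|_{(-\infty,a]}$, and
\[
|\phi^1(x)-\phi^2(x)|\le e^{-\sqrt m(x-a)}|\phi^1(a)-\phi^2(a)|\qquad(x\geq a).
\]
Since $\kappa\le\sqrt m$, part (a) now gives $\E\|\phi^1-\phi^2\|_a\le C$.
\end{proof}

\subsection{Change of mass}

A wave of frequency $\xi$ can reach the box $B$ only from a distance $O(n(1+\xi^2))$. The idea is to change the mass only in this region of phase space. The resulting perturbation is Hilbert--Schmidt.

\begin{proof}[Proof of Proposition \ref{P:mass}]
Let $\delta=m'-m$ and $R_m=(m-\partial_x^2)^{-1/2}$. Let $\zeta=\sum\zeta_je_j$ be white noise, where $(e_j)$ is an orthonormal basis of $L^2(\R)$. Consider the Gaussian fields
\[
z=S_m(t)R_m\zeta,\qquad z'=S_m(t)R_{m'}\zeta
\]
on $B$. Their series converge almost surely in $C(B)$, by the It\^o--Nisio theorem \cite{IN}.

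For $y\in C(B)$, put $U(y)=\int\chi W_K(y(0,x))\,dx$. Let $F(y)$ be the value of $\Psi$ on the solution of \eqref{duh} with free part $y$. For a random element $y$ of $C(B)$, write
\[
\langle y\rangle=\frac{\E[F(y)e^{-U(y)}]}{\E[e^{-U(y)}]} .
\]
Then $\E\Psi(u)=\langle z\rangle$ and $\E\Psi(u')=\langle z'\rangle$. We will compare both with a third field $\tilde z$.

\smallskip
\noindent\textbf{Step 1: the localized perturbation.}
Let $A$ be a large constant, to be chosen. Put $D_\xi=An(1+\xi^2)$ and
\[
\vartheta_\xi(x)=\frac1\pi\int\frac{\sin(D_\xi\eta)}{\eta}\,e^{-7n\eta^2}e^{ix\eta}\,d\eta .
\]
This is the indicator function of $[-D_\xi,D_\xi]$ convolved with a Gaussian of mass one. Hence $\|\vartheta_\xi\|_{H^1}^2\le CD_\xi$. Let
\[
d(\xi)=(\xi^2+m')^{-1/2}-(\xi^2+m)^{-1/2},\qquad|d(\xi)|\le C|\delta|(1+\xi^2)^{-3/2},
\]
and define a real operator by
\[
\mathcal Qh(x)=\frac1{\sqrt{2\pi}}\int\vartheta_\xi(x)e^{ix\xi}d(\xi)\hat h(\xi)\,d\xi .
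\]
With $\vartheta_\xi$ replaced by $1$, this would be $R_{m'}-R_m$. The operator $\mathcal K=R_m^{-1}\mathcal Q$ on $L^2$ satisfies
\begin{equation}\label{HS}
\|\mathcal K\|_{HS}^2\le C\int|d(\xi)|^2(1+\xi^2)D_\xi\,d\xi\le CA\delta^2n .
\end{equation}
We set $\tilde z=S_m(t)R_m(1+\mathcal K)\zeta=z+S_m(t)\mathcal Q\zeta$.

\smallskip
\noindent\textbf{Step 2: comparison of $\tilde z$ and $z'$.}
We have
\[
\E\|z'-\tilde z\|_{H^2(B)}^2=\frac1{2\pi}\int|d(\xi)|^2\|\mathfrak e_\xi\|_{H^2(B)}^2\,d\xi ,
\]
where $\mathfrak e_\xi(t,x)=S_m(t)[(1-\vartheta_\xi)e^{i\xi\cdot}](x)$. In terms of the entire function
\[
\mathfrak g(\eta)=e^{-7n\eta^2}e^{ix(\xi+\eta)+it\omega(\xi+\eta)},
\]
the residue theorem gives
\begin{align*}
\mathfrak e_\xi(t,x)&=\mathfrak g(0)-\frac1\pi\int_\R\frac{\sin(D_\xi\eta)}\eta\,\mathfrak g(\eta)\,d\eta\\
&=\frac1{2\pi i}\int_{\R-i}\frac{e^{-iD_\xi\eta}}{\eta}\mathfrak g(\eta)\,d\eta-\frac1{2\pi i}\int_{\R+i}\frac{e^{iD_\xi\eta}}{\eta}\mathfrak g(\eta)\,d\eta .
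\end{align*}
To justify the shift of contours, let $\eta=s+i\sigma$ with $|\sigma|\le1$. Then $|\operatorname{Im}\omega(\xi+\eta)|\le6\xi^2+6s^2+1+m$. On $B$ we have $t\le n$ and $|x|\le4n$, so
\[
|\mathfrak g(\eta)|\le\exp\big(Cn(1+\xi^2)-ns^2\big).
\]
On the two shifted contours the exponential factors have modulus $e^{-D_\xi}$. Derivatives in $(t,x)$ only add polynomial factors in $\xi$ and $s$. Hence $\|\mathfrak e_\xi\|_{H^2(B)}\le Ce^{-(A-C)n(1+\xi^2)}$, with $C$ independent of $A$. For large $A$, the Sobolev embedding gives
\[
\E\sup_B|z'-\tilde z|\le Ce^{-(A-C)n}.
\]
By Proposition \ref{P:det}(b) and $\Lambda^4T\le n$, the functions $Fe^{-U}$ and $e^{-U}$ are Lipschitz on $C(B)$ with constant $Ce^{Cn}$. By Jensen's inequality, $\E e^{-U(z')}\geq e^{-Cn}$. We can therefore fix $A$ so large that
\begin{equation}\label{step2}
|\langle z'\rangle-\langle\tilde z\rangle|\le Ce^{-n}.
\end{equation}

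\smallskip
\noindent\textbf{Step 3: comparison of $\tilde z$ and $z$.}
We claim that
\begin{equation}\label{step3}
|\langle\tilde z\rangle-\langle z\rangle|\le C\|\mathcal K\|_{HS}.
\end{equation}
We may assume that $\|\mathcal K\|_{HS}\le\frac1{10}$. Let $P_J$ be the projection onto the span of $e_1,\dots,e_J$, and put $\mathcal K_J=P_J\mathcal KP_J$. The operator $\mathcal T=S_m(t)R_m$ is bounded from $L^2(\R)$ to $C(B)$. So $\mathcal TP_J\zeta\to z$ and $\mathcal T(P_J+\mathcal K_J)\zeta\to\tilde z$ in probability in $C(B)$. It thus suffices to prove \eqref{step3} for these approximations, uniformly in $J$.

On the range of $P_J$, the vector $(P_J+\mathcal K_J)\zeta$ is Gaussian. Its inverse covariance has the form $1+M$, with $M$ symmetric and $\|M\|_{HS}\le3\|\mathcal K\|_{HS}\le\frac12$. For $0\le s\le1$, let $\pi_s$ be the probability measure on this range with density proportional to
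\[
\exp\big(-\tfrac12\langle(1+sM)h,h\rangle-U(\mathcal Th)\big).
\]
The two quantities to be compared are the values of $\int F(\mathcal Th)\,d\pi_s$ at $s=0$ and $s=1$. The function $U\circ\mathcal T$ is even and convex, and $1+sM\geq\frac12$. Using $|F|\le1$ and both parts of Lemma \ref{L:BL},
\begin{align*}
\Big|\frac d{ds}\int F(\mathcal Th)\,d\pi_s\Big|&\le\Var_{\pi_s}\big(\tfrac12\langle Mh,h\rangle\big)^{1/2}\\
&\le\Big(2\int|Mh|^2d\pi_s\Big)^{1/2}\le2\|M\|_{HS}.
\end{align*}
This proves \eqref{step3}. The proposition follows from \eqref{HS}, \eqref{step2} and \eqref{step3}.
\end{proof}

\end{document}
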